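\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\norms}[1]{\Vert #1\Vert}
\newcommand{\iprods}[1]{\langle #1\rangle}
\newcommand{\prox}{\mathrm{prox}}
\newcommand{\proj}{\mathrm{proj}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

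\title{The Exact Oracle Complexity of Convex-Concave Saddle-Point Problems with a Gaussian Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $\min_x f(x)+g(Kx)$ when $K$ is a large Gaussian matrix and $f$ and $g$ are closed convex functions, not necessarily smooth or separable.
For every pair $(f,g)$ whose state-evolution equations have a non-degenerate solution, and for every fixed $N$, we find the high-dimensional limit of the smallest relative squared distance to the solution that can be reached with $N$ products by $K$ or $K^{\top}$.
It equals the probability that a Galton--Watson process survives $N+1$ generations.
The offspring laws of this process are the Hermite spectra of the proximal operators of $f$ and $g^{*}$.
The lower bound holds for all adaptive randomized algorithms with unlimited computation.
The Arrow--Hurwicz iteration with two constant step-sizes has exactly twice the optimal error, and a smoothed version of it is exactly optimal.
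A single formula covers general convexity, strong convexity, and strong convexity with smoothness.
It gives the optimal error $9\pi^2/(2N^2)$ for random matrix games to leading order, the optimal rate $(8/\pi^2)^N$ for random semidefinite games, and the optimal linear rate for the square-root LASSO.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let $f:\R^p\to\R\cup\{+\infty\}$ and $g:\R^n\to\R\cup\{+\infty\}$ be proper, closed, and convex, let $g^{*}$ be the conjugate of $g$, and let $K\in\R^{n\times p}$.
This paper is about the saddle-point problem
\begin{equation}\label{eq:sp}
\min_{x\in\R^p}\max_{y\in\R^n}\Big\{\Lc(x,y):=f(x)+\iprods{Kx,y}-g^{*}(y)\Big\},
\end{equation}
whose primal form is the minimization of $F(x):=f(x)+g(Kx)$.
Following \cite{TD}, we speak of Case 1, Case 2, or Case 3 when none, one, or both of $f$ and $g^{*}$ are strongly convex.

\medskip
\noindent\textit{\textbf{Motivation.}}
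Nesterov's smoothing \cite{Nes}, the primal-dual hybrid gradient method (PDHG) \cite{CP}, and the accelerated smoothed gap reduction algorithm (ASGARD) \cite{TFC} solve \eqref{eq:sp} through proximal operators and products by $K$ and $K^{\top}$.
Tran-Dinh \cite{TD} showed that one variant of ASGARD has an $\mathcal{O}(1/k)$, an $\mathcal{O}(1/k^2)$, and a linear rate in the three cases.
These rates are optimal over the corresponding classes \cite{OX,ZHZ}.

Optimality over a class says little about a given model, because the lower bounds choose $f$, $g$, and $K$ against the method.
In applications, $f$ and $g$ are fixed by the model and $K$ is data.
The usual test case takes $K$ Gaussian, as the experiments of \cite{TD} do.
This leads to the following question:
\begin{itemize}
\item[] ``\textit{For a given pair $(f,g)$ and a Gaussian matrix $K$, what is the best accuracy that any method can reach with $N$ matrix-vector products, and which method reaches it?}''
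\end{itemize}

\noindent\textit{\textbf{Contribution.}}
We answer this question in the limit where the dimensions grow and $N$ is fixed.
The answer involves two probability generating functions $\phi$ and $\psi$, computed from the proximal operators of $f$ and $g^{*}$ without access to $K$.
Let $s_N:=\phi(\psi(\phi(\cdots(0))))$, where the composition has $N+1$ maps.
\begin{itemize}
\item[(i)] \textit{Lower bound} (Theorem~\ref{th:lower}). After $N$ products, every algorithm has relative squared distance at least $1-s_N$ to the primal solution. The algorithm may know $f$ and $g$ completely, randomize, and ask any bounded number of products in parallel in each of $N$ rounds.
\item[(ii)] \textit{Matching algorithm} (Theorem~\ref{th:upper}). The last iterate of a smoothed Arrow--Hurwicz iteration has error exactly $1-s_N$. Without the smoothing, the iteration uses one proximal operation of $f$ and one of $g^{*}$ per step, and its error is exactly $2(1-s_N)$. So no form of momentum, averaging, or restarting can gain more than a factor $2$ over it.
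\item[(iii)] \textit{Other criteria} (Theorem~\ref{th:loss}). The products made by the smoothed iteration are optimal for every Lipschitz loss at once.
\item[(iv)] \textit{Rates} (Corollary~\ref{co:rates} and Section~\ref{sec:models}). The optimal squared distance contracts by the factor $\phi'(1)\psi'(1)\le 1$ per pair of products, asymptotically in $N$. The rate is linear in both Case 2 and Case 3. Case 1 contains both behaviors: the rate is linear for semidefinite games and the square-root LASSO, but only $N^{-2}$ for matrix games.
\end{itemize}

To our knowledge, an average-case optimal method for \eqref{eq:sp} was previously known only when the optimality conditions are linear, where it comes from orthogonal polynomials \cite{PS,DPS,PMPP}.
Average-case lower bounds against all matrix-vector algorithms are known for eigenvector problems and linear regression \cite{SER,BHSW}.
For random linear programs and perturbed games, \cite{Xiong,AS} give dimension-dependent upper bounds.
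The worst-case number of products needed for matrix games is studied in \cite{KOS}, and local linear convergence of PDHG for semidefinite programs in \cite{Jiang}.
The results closest in spirit to ours are \cite{CMW,MW}.
They show that Bayes approximate message passing (AMP) is optimal for estimating a planted signal, among methods built from entrywise Lipschitz operations.
Our target is the solution of an optimization problem, and we place no restriction on the method.

Several of our tools are borrowed.
The unsmoothed iteration is AMP \cite{DMM,BM,BMN} started at its fixed point, and the relation of AMP to the Arrow--Hurwicz method is known \cite{RSFS}.
The recursion for $s_N$ is of the kind used in \cite{Bolt,BM2} to show that AMP iterates converge.
The scalar equations of Assumption~\ref{as:A1} are those of the convex Gaussian min-max theorem \cite{Sto,TOH,TAH}.
Gaussian conditioning is due in this context to Bolthausen \cite{Bolt}, and it was combined with a comparison inequality in \cite{Cel}.
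Our contribution is to show that the recursion bounds every algorithm and that the bound is attained.
The main step attaches to an arbitrary algorithm a Gaussian martingale that describes the conditional law of the solution given the algorithm's observations (Proposition~\ref{pr:post}).

\medskip
\noindent\textit{\textbf{Paper outline.}}
Section~\ref{sec:prelim} states the assumptions and the oracle model.
Section~\ref{sec:main} proves the lower bound and analyzes the algorithm.
Section~\ref{sec:models} evaluates the optimal error for three models.
The technical lemmas and the proof of Proposition~\ref{pr:post} are in the appendices.

\section{Basic Concepts, Assumptions, and Oracle Model}\label{sec:prelim}
Vector norms are Euclidean and matrix norms are operator norms, unless marked otherwise.
We consider a sequence of problems with $d:=p+n\to\infty$, and we omit the index $d$ from $f$, $g$, $K$, and the algorithms.
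The symbols $\xi\sim\Nc(0,I_p/d)$ and $\zeta\sim\Nc(0,I_n/d)$ denote Gaussian vectors independent of each other and of all other randomness.
We write $\Ex_\xi$ for the expectation over $\xi$ alone.

We write $U\approx V$ if $\norms{U-V}\to0$ in probability, and $U\lesssim V$ if $\max\{U-V,0\}\to0$ in probability.
An event holds \textit{with high probability} (w.h.p.) if its probability tends to one.
We often use the Gaussian Poincar\'e inequality: a locally Lipschitz function $h$ of independent $\Nc(0,1/d)$ variables satisfies $\mathrm{Var}(h)\le\Ex\norms{\nabla h}^2/d$.
In particular, $h\approx\Ex h$ if its Lipschitz constant is bounded.

\subsection{Smoothing technique and basic assumptions}
For $\alpha,\beta>0$, define Nesterov's smoothings of $f^{*}$ and $g$ with center zero:
\[
f^{*}_\alpha(u):=\max_x\big\{\iprods{u,x}-f(x)-\tfrac{\alpha}{2}\norms{x}^2\big\},\qquad
g_\beta(v):=\max_y\big\{\iprods{v,y}-g^{*}(y)-\tfrac{\beta}{2}\norms{y}^2\big\}.
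\]
The maximizers are
\[
X_\alpha(u):=\nabla f^{*}_\alpha(u)=\prox_{f/\alpha}(u/\alpha),\qquad Y_\beta(v):=\nabla g_\beta(v)=\prox_{g^{*}/\beta}(v/\beta).
\]
These maps are $1/\alpha$- and $1/\beta$-Lipschitz continuous.

\begin{assumption}\label{as:A1}
\leavevmode
\begin{itemize}
\item[(a)] The functions $f$ and $g$ are deterministic, proper, closed, and convex. The entries of $K$ are independent $\Nc(0,1/d)$ variables.
\item[(b)] There are constants $\alpha,\beta,r_x,r_y>0$ such that, as $d\to\infty$,
\begin{equation}\label{eq:se}
\begin{aligned}
\Ex\norms{X_\alpha(r_y\xi)}^2&\to r_x^2, &\qquad \Ex\iprods{\xi,X_\alpha(r_y\xi)}&\to\beta r_y,\\
\Ex\norms{Y_\beta(r_x\zeta)}^2&\to r_y^2, &\qquad \Ex\iprods{\zeta,Y_\beta(r_x\zeta)}&\to\alpha r_x.
\end{aligned}
\end{equation}
\item[(c)] For every $c\neq1$ in some neighborhood of $1$,
\begin{equation}\label{eq:nondeg}
\begin{aligned}
&\liminf_{d\to\infty}\ \Ex\big[\norms{X_{\alpha/c}(r_y\xi)-cX_\alpha(r_y\xi)}^2+\norms{Y_{c\beta}(cr_x\zeta)-Y_\beta(r_x\zeta)}^2\big]>0,\\
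&\liminf_{d\to\infty}\ \Ex\big[\norms{Y_{\beta/c}(r_x\zeta)-cY_\beta(r_x\zeta)}^2+\norms{X_{c\alpha}(cr_y\xi)-X_\alpha(r_y\xi)}^2\big]>0.
\end{aligned}
\end{equation}
\end{itemize}
\end{assumption}

The relations \eqref{eq:se} are the state-evolution equations.
Condition (c) holds whenever their solution is isolated.
Indeed, if the first limit in \eqref{eq:nondeg} is zero, then $(\alpha/c,c\beta,cr_x,r_y)$ also satisfies \eqref{eq:se} along a subsequence, and similarly for the second limit.
Existence and uniqueness of a solution is the usual hypothesis in the exact analysis of Gaussian models \cite{TAH}.
We verify (b) and (c) for our examples in Section~\ref{sec:models}.
Since $\Ex\iprods{\xi,X_\alpha(r_y\xi)}\le r_yp/(\alpha d)$, condition (b) forces $p\to\infty$, and likewise $n\to\infty$.

From now on, $X:=X_\alpha$ and $Y:=Y_\beta$.
The pair $(x^{\star},y^{\star})$ is an arbitrary measurable choice of a saddle-point of \eqref{eq:sp}.
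We will prove that one exists w.h.p.

\subsection{The oracle model}
\begin{definition}
An \textit{$(N,B)$-method} knows $f$ and $g$ and has a random seed independent of $K$.
In each of $N$ rounds, it submits $B$ pairs $(x,y)\in\R^p\times\R^n$ and receives $(Kx,K^{\top}y)$ for each pair.
It then outputs a pair $(\check{x},\check{y})$.
The queries and the output are arbitrary measurable functions of the seed and the answers from earlier rounds.
\end{definition}

Any algorithm that makes $N$ products by $K$ or $K^{\top}$, in any order, is an $(N,1)$-method.
Proximal operations and all other computations are free.

\subsection{Two generating functions}
For $q\in[-1,1]$, let $\xi_q:=q\xi+\sqrt{1-q^2}\,\xi'$, where $\xi'$ is an independent copy of $\xi$, and define $\zeta_q$ in the same way.
Set
\begin{equation}\label{eq:pgf}
\phi(q):=\frac{\Ex\iprods{X(r_y\xi),X(r_y\xi_q)}}{\Ex\norms{X(r_y\xi)}^2},\qquad
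\psi(q):=\frac{\Ex\iprods{Y(r_x\zeta),Y(r_x\zeta_q)}}{\Ex\norms{Y(r_x\zeta)}^2},
\end{equation}
and
\begin{equation}\label{eq:rec}
s_0:=\phi(0),\quad t_0:=\psi(0),\qquad s_{N+1}:=\phi(t_N),\quad t_{N+1}:=\psi(s_N).
\end{equation}
Let $\mu_f,\mu_{g^{*}}\ge0$ be strong convexity parameters of $f$ and $g^{*}$ that do not depend on $d$.

\begin{lemma}\label{le:pgf}
The function $\phi$ is the generating function of a probability distribution on $\{0,1,2,\dots\}$, and
\[
\frac{\beta^2r_y^2}{r_x^2}-o(1)\le\phi'(0)\le\phi'(1)\le\frac{\beta r_y^2}{(\alpha+\mu_f)r_x^2}+o(1).
\]
The same holds for $\psi$ with $(\alpha,r_x,\mu_f)$ and $(\beta,r_y,\mu_{g^{*}})$ exchanged.
In particular, $\phi$ and $\psi$ are nondecreasing on $[0,1]$ and Lipschitz continuous on $[-1,1]$, uniformly in $d$.
\end{lemma}

\begin{proof}
Write $X(r_y\xi)=\sum_{j\ge0}X^{[j]}$, where $X^{[j]}$ is the Hermite component of degree $j$, and let $w_j:=\Ex\norms{X^{[j]}}^2$.
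Mehler's formula gives $\phi(q)=\sum_jw_jq^j/\sum_jw_j$, and $\sum_jw_j\to r_x^2$ by \eqref{eq:se}.
As $\xi$ has degree one and $\Ex\norms{\xi}^2\le1$, we have $w_1\ge(\Ex\iprods{\xi,X(r_y\xi)})^2\to\beta^2r_y^2$.

The Jacobian $J$ of $X$ at $r_y\xi$ exists almost surely, is symmetric, and satisfies $0\preceq J\preceq(\alpha+\mu_f)^{-1}I$.
Gaussian integration by parts therefore gives
\[
\sum_jjw_j=\frac{r_y^2}{d}\Ex\norms{J}_F^2\le\frac{r_y^2\,\Ex\,\tr J}{d(\alpha+\mu_f)}=\frac{r_y\Ex\iprods{\xi,X(r_y\xi)}}{\alpha+\mu_f}\to\frac{\beta r_y^2}{\alpha+\mu_f}.\qedhere
\]
\end{proof}

Consider a branching process with one ancestor whose offspring generating function alternates between $\phi$ and $\psi$, starting with $\phi$.
By \eqref{eq:rec}, $1-s_N$ is the probability that its generation $N+1$ is nonempty.

\medskip
\noindent\textbf{Normalization and symmetry.}
Replacing $\Lc(x,y)$ by $\Lc(r_xx,r_yy)/(r_xr_y)$ changes $(\alpha,\beta,r_x,r_y)$ into $(\alpha r_x/r_y,\beta r_y/r_x,1,1)$.
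It preserves $K$, $\phi$, $\psi$, Assumption~\ref{as:A1}, and relative errors, and it only rescales the iterates of Algorithm~\ref{alg:A1} below.
\emph{In Subsection~\ref{subsec:learn}, in the proofs of Theorems~\ref{th:lower}--\ref{th:loss}, and in the appendices, we therefore take $r_x=r_y=1$.}
The setting is also symmetric under the exchange of $(f,x,\alpha,K)$ with $(g^{*},y,\beta,-K^{\top})$.
We call the statement obtained by this exchange the \textit{mirror statement}.

\section{The Optimal Error and an Algorithm That Attains It}\label{sec:main}

\subsection{What a method learns from its products}\label{subsec:learn}
Fix $N$, $B$, and an $(N,B)$-method, and number its query pairs $1,\dots,NB$.
By Gram--Schmidt, choose orthonormal vectors $e_1,e_2,\ldots\in\R^p$ and $h_1,h_2,\ldots\in\R^n$ such that the first $k$ pairs lie in the ranges of
\[
E_k:=[e_1,\dots,e_k]\qquad\text{and}\qquad H_k:=[h_1,\dots,h_k].
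\]
If a query adds no new direction, we choose one arbitrarily, using only the seed and the earlier rounds.
Let $P_k:=I-E_kE_k^{\top}$ and $Q_k:=I-H_kH_k^{\top}$.
The first lemma is the standard description of a Gaussian matrix after adaptive queries.
Lemmas~\ref{le:dec}--\ref{le:shadow} are proved in Appendix~\ref{apdx:A1}.

\begin{lemma}\label{le:dec}
On an enlarged probability space, there are random vectors $\xi_i\in\R^p$ and $\zeta_i\in\R^n$ with the following properties.
Let $\Xi_k:=[\xi_1,\dots,\xi_k]$ and $Z_k:=[\zeta_1,\dots,\zeta_k]$, and let $\Fc_k$ be generated by the seed, $\Xi_k$, and $Z_k$.
\begin{itemize}
\item[$\mathrm{(a)}$] Given $\Fc_{k-1}$, the pair $(\xi_k,\zeta_k)$ has the law of $(\xi,\zeta)$. The first $k$ answers are $\Fc_k$-measurable, and $e_k,h_k$ are $\Fc_{k-1}$-measurable.
\item[$\mathrm{(b)}$] Given $\Fc_k$, the matrix $Q_kKP_k$ has the law of $Q_k\tilde{K}P_k$, where $\tilde{K}$ is an independent copy of $K$.
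\item[$\mathrm{(c)}$] $K\approx Z_kE_k^{\top}-H_k\Xi_k^{\top}+Q_kKP_k$.
\end{itemize}
\end{lemma}

For $c$ in the unit ball of $\R^k$, put $\tilde{c}:=(c,\sqrt{1-\norms{c}^2})\in\R^{k+1}$ and
\[
\bar{X}(c):=\Ex_\xi X([\Xi_k,\xi]\tilde{c}),\qquad\bar{Y}(c):=\Ex_\zeta Y([Z_k,\zeta]\tilde{c}).
\]
The next estimates are uniform in $c$, so they apply also to random $c$.

\begin{lemma}\label{le:lln}
Uniformly over $c,c'$ in the unit ball of $\R^k$, we have
\[
\iprods{\bar{X}(c),\bar{X}(c')}\approx\phi(\iprods{c,c'}),\qquad\Xi_k^{\top}\bar{X}(c)\approx\beta c,
\]
and the mirror statements $\iprods{\bar{Y}(c),\bar{Y}(c')}\approx\psi(\iprods{c,c'})$ and $Z_k^{\top}\bar{Y}(c)\approx\alpha c$.
\end{lemma}

We now attach two sequences $a^k,b^k\in\R^k$ of norm at most one to the method.
They will predict the coordinates of $x^{\star}$ and $y^{\star}$ in the explored directions.
Start with empty vectors $a^0$ and $b^0$.
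Given $a^k$ and $b^k$, set
\[
\bar{x}^k:=\bar{X}(b^k),\qquad\bar{y}^k:=\bar{Y}(a^k).
\]
Let $a^{k+1}:=(a^k,a_{k+1})$, where $a_{k+1}$ is the number closest to $\iprods{e_{k+1},\bar{x}^k}$ subject to $\norms{a^{k+1}}\le1$.
Define $b^{k+1}$ in the same way from $\iprods{h_{k+1},\bar{y}^k}$.
Note that $a_{k+1}$ and $b_{k+1}$ are $\Fc_k$-measurable.
Finally, let
\begin{equation}\label{eq:hat}
u^k:=[\Xi_k,\xi]\tilde{b}^k,\quad v^k:=[Z_k,\zeta]\tilde{a}^k,\qquad\hat{x}^k:=X(u^k),\quad\hat{y}^k:=Y(v^k),
\end{equation}
so that $\bar{x}^k=\Ex[\hat{x}^k\mid\Fc_k]$ and $\bar{y}^k=\Ex[\hat{y}^k\mid\Fc_k]$.

\begin{lemma}\label{le:shadow}
For $k\le NB$, the following statements and their mirror statements hold.
\begin{itemize}
\item[$\mathrm{(a)}$] The vector $u^k$ has exactly the law of $\xi$.
\item[$\mathrm{(b)}$] $E_k^{\top}\hat{x}^k\approx a^k$, and $a_k\approx\iprods{e_k,\bar{x}^{k-1}}$ if $k\geq1$.
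\item[$\mathrm{(c)}$] If $E_k$ is $\Fc_j$-measurable for some $j\le k$, then $\norms{a^k}\lesssim\norms{\bar{x}^j}$.
\end{itemize}
\end{lemma}

The key estimate says that, given the first $k$ answers, the true solution $x^{\star}$ behaves like $\hat{x}^k$.
Its proof is in Appendix~\ref{apdx:A2}.

\begin{proposition}\label{pr:post}
Under Assumption~\ref{as:A1}, problem \eqref{eq:sp} has a saddle-point w.h.p., and $\norms{x^{\star}}\approx1$.
For every $k\le NB$ and every $\Fc_k$-measurable $1$-Lipschitz function $\omega:\R^p\to\R$, we have
\begin{equation}\label{eq:post}
E_k^{\top}x^{\star}\approx a^k\qquad\text{and}\qquad\omega(x^{\star})\approx\Ex[\omega(\hat{x}^k)\mid\Fc_k].
\end{equation}
In particular, for every $\Fc_k$-measurable vector $e$ whose norm is bounded in probability,
\begin{equation}\label{eq:postlin}
\iprods{e,x^{\star}}\approx\iprods{e,\bar{x}^k}.
\end{equation}
The mirror statements hold for $y^{\star}$.
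\end{proposition}

\subsection{The lower bound}
\begin{theorem}\label{th:lower}
Suppose that Assumption~\ref{as:A1} holds.
Then $\norms{x^{\star}}\approx r_x$ and $\norms{y^{\star}}\approx r_y$.
For all fixed $N\ge0$ and $B\ge1$, the output of every $(N,B)$-method satisfies
\begin{equation}\label{eq:lower}
1-s_N\lesssim\frac{\norms{\check{x}-x^{\star}}^2}{\norms{x^{\star}}^2}\qquad\text{and}\qquad1-t_N\lesssim\frac{\norms{\check{y}-y^{\star}}^2}{\norms{y^{\star}}^2}.
\end{equation}
\end{theorem}

\begin{proof}
The statement on the norms is part of Proposition~\ref{pr:post}.
We first show by induction on $j\le N$ that
\begin{equation}\label{eq:ind}
\norms{\bar{x}^{jB}}^2\lesssim s_j\qquad\text{and}\qquad\norms{\bar{y}^{jB}}^2\lesssim t_j.
\end{equation}
Lemma~\ref{le:lln} gives $\norms{\bar{x}^k}^2\approx\phi(\norms{b^k}^2)$ and $\norms{\bar{y}^k}^2\approx\psi(\norms{a^k}^2)$, which proves the case $j=0$.
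The directions used in round $j+1$ are $\Fc_{jB}$-measurable.
Hence, Lemma~\ref{le:shadow}(c) and \eqref{eq:ind} give
\begin{equation}\label{eq:ab}
\norms{a^{(j+1)B}}^2\lesssim s_j\qquad\text{and}\qquad\norms{b^{(j+1)B}}^2\lesssim t_j.
\end{equation}
Since $\phi$ and $\psi$ are nondecreasing and uniformly Lipschitz, \eqref{eq:ind} follows for $j+1$.

Now let $\bar{x}:=\bar{x}^{NB}$, and write $\check{x}=\bar{x}+\rho e$ with $\rho\ge0$ and an $\Fc_{NB}$-measurable unit vector $e$.
Minimizing over $\rho$, we get
\[
\norms{\check{x}-x^{\star}}^2\ge\norms{x^{\star}-\bar{x}}^2-\iprods{e,x^{\star}-\bar{x}}^2=\norms{x^{\star}}^2-\norms{\bar{x}}^2-2\iprods{\bar{x},x^{\star}-\bar{x}}-\iprods{e,x^{\star}-\bar{x}}^2.
\]
The last two terms vanish by \eqref{eq:postlin}.
With $\norms{x^{\star}}\approx1$ and \eqref{eq:ind}, this proves the first bound in \eqref{eq:lower}.
The second is its mirror statement.
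\end{proof}

If $\mu_f>0$, then $F(\check{x})-F(x^{\star})\ge\frac{\mu_f}{2}\norms{\check{x}-x^{\star}}^2$, so Theorem~\ref{th:lower} also bounds the primal objective residual from below.

\subsection{The optimal algorithm}
Algorithm~\ref{alg:A1} has a plain variant (P) and a smoothed variant (S).
Variant P is the Arrow--Hurwicz iteration \cite{AHU}.
It is also the primal-dual step of ASGARD \cite{TD}, with constant parameters, no momentum, and the proximal center moved to $y^k$.
Variant S averages each proximal operator over a Gaussian perturbation whose variance is the current optimal error.

\begin{algorithm}[ht!]
\caption{(Plain and smoothed Arrow--Hurwicz iteration)}\label{alg:A1}
\begin{algorithmic}[1]
\State \textbf{Initialization:} Take $(\alpha,\beta,r_x,r_y)$ from \eqref{eq:se} and set $y^0:=0$.
\State Variant P: draw $x^0:=X(r_y\xi)$, and set $\sigma_k:=0$ and $\tau_k:=0$.
\State Variant S: set $x^0:=\Ex X(r_y\xi)$, \ $\sigma_k:=r_x\sqrt{1-s_{2k}}$, \ and \ $\tau_k:=r_y\sqrt{1-t_{2k+1}}$.
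\State \textbf{For $k:=0,1,\dots$ do}
\[
\left\{\begin{aligned}
y^{k+1}&:=\Ex_\zeta\,\prox_{g^{*}/\beta}\big(y^k+\tfrac{1}{\beta}Kx^k+\tfrac{\sigma_k}{\beta}\zeta\big),\\
x^{k+1}&:=\Ex_\xi\,\prox_{f/\alpha}\big(x^k-\tfrac{1}{\alpha}K^{\top}y^{k+1}+\tfrac{\tau_k}{\alpha}\xi\big).
\end{aligned}\right.
\]
\State \textbf{EndFor}
\end{algorithmic}
\end{algorithm}

Computing $y^k$ takes $2k-1$ products, and computing $x^k$ takes $2k$.

\begin{theorem}\label{th:upper}
Suppose that Assumption~\ref{as:A1} holds, and fix $k\ge1$.
\begin{itemize}
\item[$\mathrm{(a)}$] Variant S satisfies
\[
\frac{\norms{x^k-x^{\star}}^2}{\norms{x^{\star}}^2}\approx1-s_{2k}\qquad\text{and}\qquad\frac{\norms{y^k-y^{\star}}^2}{\norms{y^{\star}}^2}\approx1-t_{2k-1}.
\]
\item[$\mathrm{(b)}$] Variant P satisfies the same relations with both right-hand sides multiplied by $2$.
\end{itemize}
Together with the mirror algorithm, which covers the other parities, this shows that each bound in \eqref{eq:lower} is attained for every $N$ with $N$ single products.
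\end{theorem}

\begin{proof}
Regard the first $k$ iterations as a $(2k,1)$-method.
Let $E,H,\Xi,Z,a,b,\bar{X},\bar{Y}$ be the objects of Subsection~\ref{subsec:learn} after its last round.
Then $x^0,\dots,x^{k-1}$ lie in the range of $E$, and $y^0,\dots,y^k$ lie in the range of $H$.
Put $\rho_j:=1$ for Variant P and $\rho_j:=s_{2j}$ for Variant S.
In both variants,
\[
\sigma_j^2=1-\rho_j,\qquad\tau_j^2=1-\psi(\rho_j),\qquad\rho_{j+1}=\phi(\psi(\rho_j)).
\]
We prove by induction on $j\le k$ that
\begin{equation}\label{eq:hyp}
\norms{x^j}^2\approx\rho_j,\qquad\iprods{x^j,x^{\star}}\approx s_{2j},\qquad\Xi^{\top}x^j\approx\beta H^{\top}y^j.
\end{equation}

For $j=0$, the first relation follows from \eqref{eq:se}, \eqref{eq:pgf}, and concentration.
The point $x^0$ is $\Fc_0$-measurable, so \eqref{eq:postlin} gives $\iprods{x^0,x^{\star}}\approx\iprods{x^0,\bar{x}^0}\approx\norms{\bar{x}^0}^2\approx s_0$.
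It is independent of $\Xi$, so $\Xi^{\top}x^0\approx0$.

Assume \eqref{eq:hyp} for some $j<k$.
Let $c$ be the projection of $E^{\top}x^j$ onto the unit ball, so that $c\approx E^{\top}x^j$ and $\norms{c}^2\approx\rho_j$.
Lemma~\ref{le:dec}(c) and \eqref{eq:hyp} give
\[
Kx^j\approx ZE^{\top}x^j-H\Xi^{\top}x^j\approx Zc-\beta y^j.
\]
Since $y^{j+1}=\Ex_\zeta Y(\beta y^j+Kx^j+\sigma_j\zeta)$ and $\sigma_j\approx\sqrt{1-\norms{c}^2}$, we obtain $y^{j+1}\approx\bar{Y}(c)$.
Lemma~\ref{le:lln} then yields
\[
\norms{y^{j+1}}^2\approx\psi(\rho_j)\qquad\text{and}\qquad Z^{\top}y^{j+1}\approx\alpha E^{\top}x^j.
\]
Moreover, $\iprods{c,a}\approx\iprods{E^{\top}x^j,E^{\top}x^{\star}}=\iprods{x^j,x^{\star}}$ by \eqref{eq:post}.
Hence, Proposition~\ref{pr:post} and Lemma~\ref{le:lln} give
\[
\iprods{y^{j+1},y^{\star}}\approx\iprods{\bar{Y}(c),\bar{Y}(a)}\approx\psi(\iprods{c,a})\approx\psi(s_{2j})=t_{2j+1}.
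\]

Next, let $c'$ be the projection of $H^{\top}y^{j+1}$ onto the unit ball.
By Lemma~\ref{le:dec}(c) again,
\begin{equation}\label{eq:field}
\alpha x^j-K^{\top}y^{j+1}\approx\alpha x^j-EZ^{\top}y^{j+1}+\Xi H^{\top}y^{j+1}\approx\Xi c'.
\end{equation}
Thus $x^{j+1}\approx\bar{X}(c')$.
As before, $\norms{x^{j+1}}^2\approx\phi(\psi(\rho_j))$, $\ \Xi^{\top}x^{j+1}\approx\beta H^{\top}y^{j+1}$, and
\[
\iprods{x^{j+1},x^{\star}}\approx\phi(\iprods{c',b})\approx\phi(\iprods{y^{j+1},y^{\star}})\approx s_{2j+2}.
\]
This completes the induction.
Expanding the squares, we get
\[
\norms{x^k-x^{\star}}^2\approx\rho_k-2s_{2k}+1\qquad\text{and}\qquad\norms{y^k-y^{\star}}^2\approx\psi(\rho_{k-1})-2t_{2k-1}+1,
\]
which proves (a) and (b).
\end{proof}

\begin{remark}
The iterates of Variant P are outputs of proximal operators.
They therefore keep the sparsity or low rank that motivates last-iterate guarantees in \cite{TD}, at the cost of a factor $2$ in squared error.
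In Variant S, the expectations are one-dimensional integrals when $f$ and $g$ are separable.
In general, they can be replaced by averages of $M$ samples, with any $M=M(d)\to\infty$.
The resulting error is $\mathcal{O}(M^{-1/2})$ in $L^2$, and the proof is unchanged.
\end{remark}

\subsection{Other error criteria}
Let $\ell:\R^p\times\R^p\to[0,\infty)$ be continuous and $1$-Lipschitz in its second argument.
An example is $\ell(x,x')=\norms{x-x'}_1/\sqrt{p}$.
Define
\[
R(w,\sigma):=\inf_x\Ex_\xi\,\ell\big(x,X(w+\sigma\xi)\big),\qquad\Rc(t):=\Ex R\big(r_y\sqrt{t}\,\xi,\ r_y\sqrt{1-t}\big).
\]
Thus $\Rc(t)$ is the Bayes risk of estimating $X(r_y\xi)$ when a fraction $t$ of the variance of $\xi$ has been observed.

\begin{theorem}\label{th:loss}
Under Assumption~\ref{as:A1}, every $(N,B)$-method with $N\ge1$ satisfies $\Rc(t_{N-1})\lesssim\ell(\check{x},x^{\star})$.
Conversely, run $k\ge1$ iterations of Variant S, and let $\check{x}$ attain the infimum in $R(\alpha x^{k-1}-K^{\top}y^k,\tau_{k-1})$ within $1/d$.
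Then $\ell(\check{x},x^{\star})\approx\Rc(t_{2k-1})$.
\end{theorem}

\begin{proof}
The function $R$ is $1/\alpha$-Lipschitz in each argument.
Hence, $\Rc$ is uniformly continuous, with a modulus independent of $d$.
It is nonincreasing, because the expectation of an infimum is at most the infimum of the expectation.
The net argument in the proof of Lemma~\ref{le:lln} gives $R(\Xi c,\sqrt{1-\norms{c}^2})\approx\Rc(\norms{c}^2)$ uniformly over the unit ball.
Let $\Xi$ and $b$ refer to the last round, and put $\sigma:=\sqrt{1-\norms{b}^2}$.
By \eqref{eq:post},
\begin{equation}\label{eq:loss}
\ell(\check{x},x^{\star})\approx\Ex_\xi\,\ell\big(\check{x},X(\Xi b+\sigma\xi)\big)\ge R(\Xi b,\sigma)\approx\Rc(\norms{b}^2).
\end{equation}
Since $\norms{b}^2\lesssim t_{N-1}$ by \eqref{eq:ab}, the lower bound follows.

For Variant S, we have $N=2k$.
The vector $c'$ in \eqref{eq:field} with $j=k-1$ satisfies $\norms{c'}^2\approx\iprods{c',b}\approx t_{2k-1}$.
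Since $\norms{b}^2\lesssim t_{2k-1}$, this forces $b\approx c'$.
Therefore, $\alpha x^{k-1}-K^{\top}y^k\approx\Xi b$ and $\tau_{k-1}\approx\sigma$, so the two sides of the inequality in \eqref{eq:loss} differ by a term that tends to zero in probability.
\end{proof}

\subsection{The optimal rates in the three cases}
Suppose now that $\phi$ and $\psi$ converge pointwise as $d\to\infty$.
By Lemma~\ref{le:pgf}, this always happens along a subsequence.
The limits are probability generating functions, because the means are bounded.
In this subsection and in Section~\ref{sec:models}, $\phi$, $\psi$, and $s_N$ denote the limits.

\begin{corollary}\label{co:rates}
Let $\chi:=\phi\circ\psi$ and $\lambda:=\chi'(1)=\phi'(1)\psi'(1)$.
Then
\begin{equation}\label{eq:lam}
(\alpha\beta)^2\le\lambda\le\frac{\alpha}{\alpha+\mu_f}\cdot\frac{\beta}{\beta+\mu_{g^{*}}},
\end{equation}
and the optimal error satisfies
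\[
1-s_{2k}\le\min\Big\{\lambda^k,\ \frac{1}{1+\chi(0)k}\Big\}\qquad\text{and}\qquad\lim_{k\to\infty}(1-s_{2k})^{1/k}=\lambda.
\]
\end{corollary}

\begin{proof}
The bounds \eqref{eq:lam} follow from Lemma~\ref{le:pgf} and Fatou's lemma.
Put $\delta_k:=1-s_{2k}$, so that $\delta_{k+1}=1-\chi(1-\delta_k)$.
As $\phi$ and $\psi$ are strictly increasing, $\delta_k>0$.
Convexity of $\chi$ gives $\delta_{k+1}\le\lambda\delta_k$.

The function $(\chi(q)-1+\lambda(1-q))/(1-q)^2$ is a power series with nonnegative coefficients, so on $[0,1)$ it is at least its value at $q=0$.
Using $\lambda\le1$, we get
\[
\delta_{k+1}\le\lambda\delta_k(1-\delta_k)+(1-\chi(0))\delta_k^2\le\delta_k-\chi(0)\delta_k^2.
\]
Hence, $1/\delta_{k+1}\ge1/\delta_k+\chi(0)$.
If $\chi(0)>0$, then $\delta_k\to0$ and $\delta_{k+1}/\delta_k\to\lambda$.
If $\chi(0)=0$, then $\chi$ is the identity, since its mean is at most one.
In that case, $\delta_k$ is constant and $\lambda=1$.
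\end{proof}

In Cases 2 and 3, \eqref{eq:lam} gives $\lambda<1$.
So one strongly convex term already yields a linear rate on Gaussian data, whereas the worst-case rate in Case 2 is $\mathcal{O}(1/k^2)$.
In Case 1, the worst case has no dimension-free rate for the distance to the solution.
Here the squared distance is $\mathcal{O}(1/k)$ unless $\chi$ is the identity.

\section{Three Representative Models}\label{sec:models}
This section contains exact calculations; we report no simulations.

\subsection{Matrix games and semidefinite games}
Let $p=n$, and let $C$ be either $\R^n_{+}$ or the cone of positive semidefinite matrices of order $m$.
In the second case, $n=m(m+1)/2$, and we use an orthonormal basis for the Frobenius inner product.
Let $\mathbf{e}$ be the all-ones vector or the identity matrix, scaled to unit norm.
Let $f$ and $g^{*}$ both be the indicator function of
\[
\Xc:=\{x\in C:\iprods{\mathbf{e},x}=\kappa\}.
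\]
Relative errors do not depend on $\kappa>0$.
We choose $\kappa:=\lim\Ex\iprods{\mathbf{e},2\xi_{+}}$, where $\xi_{+}:=\proj_C(\xi)$.
This is $1/\sqrt{\pi}$ for the orthant and $4\sqrt{2}/(3\pi)$ for the semidefinite cone.

Assumption~\ref{as:A1} holds with $\alpha=\beta=\frac12$ and $r_x=r_y=1$.
To see this, let $t:=\iprods{\mathbf{e},2\xi_{+}}/\kappa$, so that $t\approx1$.
Then
\[
2\xi_{+}=\proj_{t\Xc}(2\xi)=t\,\proj_{\Xc}(2\xi/t)\approx\proj_{\Xc}(2\xi)=X(\xi).
\]
By the Poincar\'e inequality, the difference $2\xi_+-X(\xi)$ also tends to zero in $L^2$.
By symmetry, $\Ex\norms{2\xi_{+}}^2=1$ and $\Ex\iprods{\xi,2\xi_{+}}=\frac12$, which gives \eqref{eq:se}.
Condition \eqref{eq:nondeg} holds because $\iprods{\mathbf{e},X_{\alpha/c}(\xi)-cX(\xi)}=(1-c)\kappa$.
Finally, $\psi=\phi$.

\medskip
\noindent\textit{Matrix games.}
For the orthant, $\phi$ is the arc-cosine kernel \cite{CS}:
\[
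\phi(q)=\tfrac{1}{\pi}\big(\sqrt{1-q^2}+q(\pi-\arccos q)\big),\qquad\phi'(q)=1-\tfrac{1}{\pi}\arccos q.
\]
Hence, $\lambda=1$ and $1-\phi(1-\delta)=\delta-\frac{2\sqrt{2}}{3\pi}\delta^{3/2}+\mathcal{O}(\delta^{5/2})$.
The increments of $(1-s_N)^{-1/2}$ therefore tend to $\sqrt{2}/(3\pi)$, and
\begin{equation}\label{eq:game}
1-s_N\sim\frac{9\pi^2}{2N^2}\qquad(N\to\infty).
\end{equation}
This asymptotic formula for the iterated kernel is known from the study of deep networks \cite{HDR}.
Here it says that an equilibrium strategy of a large Gaussian game can be found to relative distance $\varepsilon$ with $(1+o(1))\,3\pi/(\sqrt{2}\,\varepsilon)$ products as $\varepsilon\to0$, and with no fewer.

\medskip
\noindent\textit{Semidefinite games.}
Now $M:=\sqrt{2m}\,\xi$ is a matrix from the Gaussian orthogonal ensemble, with limiting spectrum $[-2,2]$.
Let $M_q:=\sqrt{2m}\,\xi_q$, and let $U_j(2\cos\theta):=\sin((j+1)\theta)/\sin\theta$ be the orthonormal polynomials of the semicircle law.
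Asymptotic freeness \cite[Section 5.4]{AGZ} and the free Wick formula \cite{BKS} give
\[
\tfrac1m\Ex\,\tr[U_i(M)U_j(M_q)]\to q^j\ \text{ if } i=j,\qquad\text{and }\to0\ \text{ otherwise}.
\]
By Wigner's theorem, we may approximate $s_{+}=(s+|s|)/2$ by polynomials in $L^2$ of the semicircle law.
The coefficient of $U_{l-1}$ in $|s|$ is zero for even $l$.
For odd $l$, it is $\frac4\pi\int_0^{\pi/2}\sin2\theta\sin l\theta\,d\theta=\pm8/(\pi(l^2-4))$.
Therefore,
\[
\phi(q)=\frac q2+\frac{32}{\pi^2}\sum_{l=1,3,5,\dots}\frac{q^{l-1}}{(l^2-4)^2}.
\]
From $\phi(1)=1$, we get $\sum_l(l^2-4)^{-2}=\pi^2/64$.
Also, $\sum_ll(l^2-4)^{-2}=\frac18\sum_l[(l-2)^{-2}-(l+2)^{-2}]=\frac14$.
Thus $\phi'(1)=8/\pi^2$.
Since $\phi''(1)<\infty$, there is a constant $C_0>0$ with
\begin{equation}\label{eq:sdp}
1-s_N\sim C_0\,(8/\pi^2)^N\qquad(N\to\infty).
\end{equation}
By \eqref{eq:game} and \eqref{eq:sdp}, large random semidefinite games need exponentially fewer products than large random matrix games for the same small relative distance.

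\subsection{The square-root LASSO}
The experiments in \cite{TD} include the minimization of $\norms{Kw-(Kx^{\natural}+\varepsilon)}+\frac{\eta}{\sqrt{d}}\norms{w}_1$, where $x^{\natural}$ is a signal, $\varepsilon$ is a noise vector, and $\eta>0$.
With $x:=w-x^{\natural}$, this is \eqref{eq:sp} for
\[
f(x):=\tfrac{\eta}{\sqrt{d}}\norms{x+x^{\natural}}_1\qquad\text{and}\qquad g(v):=\norms{v-\varepsilon}.
\]
We condition on $x^{\natural}$ and $\varepsilon$.
Suppose that $n/d\to\nu\in(0,1)$, that $\norms{\varepsilon}\to\sigma>0$, and that the empirical law of $\sqrt{d}\,x^{\natural}$ converges weakly to the law of a random variable $W$.
Let $G\sim\Nc(0,1)$ be independent of $W$.
For $\tau>0$, put
\[
h:=\mathrm{soft}(W+\tau G;\eta\tau)-W,\qquad\vartheta:=\tfrac{1-\nu}{\nu}\,\Pb(|W+\tau G|>\eta\tau),
\]
where $\mathrm{soft}(\cdot\,;t)$ is soft-thresholding at level $t$.
The number $\vartheta$ is the state-evolution prediction for the support size divided by $n$.
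Assume that $\tau$ solves
\[
\nu^2\tau^2=\sigma^2+\nu(1-\nu)\Ex h^2,\qquad\text{and that}\qquad\vartheta<1.
\]
For $W=0$, such a $\tau$ exists whenever $(1-\nu)\Pb(|G|>\eta)<\nu$, because $\Ex(|G|-\eta)_{+}^2\le\Pb(|G|>\eta)$.

Take $\alpha:=1/\tau$, $\beta:=\nu\tau\vartheta$, $r_x^2:=(1-\nu)\Ex h^2$, and $r_y:=1$.
The map $X$ acts coordinatewise as $h/\sqrt{d}$.
Since $\norms{r_x\zeta-\varepsilon}\approx\nu\tau>\beta$, we have $Y(r_x\zeta)\approx(r_x\zeta-\varepsilon)/(\nu\tau)$.
These formulas and $\Ex[Gh]=\tau\Pb(|W+\tau G|>\eta\tau)$ give \eqref{eq:se}.
For $c\neq1$ near $1$, the vector $Y_{\beta/c}(r_x\zeta)$ has unit norm w.h.p., and $Y_{c\beta}(cr_x\zeta)$ has the direction of $cr_x\zeta-\varepsilon$.
This gives \eqref{eq:nondeg}.
Finally,
\[
\phi'(1)=\frac{\tau^2\Pb(|W+\tau G|>\eta\tau)}{\Ex h^2},\qquad\psi(q)=\frac{\sigma^2+\nu r_x^2q}{\nu^2\tau^2},\qquad\text{so that}\qquad\lambda=\vartheta.
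\]
This problem belongs to Case 1, where the guarantee of ASGARD is $\mathcal{O}(1/k)$.
Its optimal rate is linear, with factor $\vartheta$ per iteration.

An ordinary solver sees only the vector $Kx^{\natural}+\varepsilon$, which costs one product to form.
Its error after $N$ further products is therefore at least $r_x^2(1-s_{N+1})$, so it cannot beat the factor $\vartheta$.
When $x^{\natural}\neq0$, however, the matching Algorithm~\ref{alg:A1} uses $x^{\natural}$.

\section{Concluding Remarks}
We have determined, for each pair $(f,g)$ satisfying Assumption~\ref{as:A1}, the exact accuracy that $N$ products with a Gaussian matrix allow.
A smoothed Arrow--Hurwicz iteration attains this accuracy, and the plain iteration comes within a factor $2$.

The results have three limitations.
First, the dimension tends to infinity before $N$ does.
We do not claim that Algorithm~\ref{alg:A1} converges for fixed $d$; for matrix games, the product of its step-sizes is about $8/\norms{K}^2$, far outside the classical range.
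Second, our criteria measure closeness to the solution, and the optimal duality gap in Case 1 remains open.
Third, the lower bound uses the Gaussian law.
It fails for entries $\pm1/\sqrt{d}$, where a single exact product with $(1,3,9,\dots)$ reveals $K$.

\appendix

\section{Appendix 1: Technical Lemmas}\label{apdx:A1}

\begin{proof}[Proof of Lemma~\ref{le:dec}]
Let $\xi_i'$ and $\zeta_i'$ be independent copies of $\xi$ and $\zeta$, and set
\[
\zeta_i:=Q_{i-1}Ke_i+(I-Q_{i-1})\zeta_i',\qquad\xi_i:=-P_iK^{\top}h_i+(I-P_i)\xi_i'.
\]
Since $P_{i-1}=e_ie_i^{\top}+P_i$ and $Q_{i-1}=h_ih_i^{\top}+Q_i$, we have
\begin{equation}\label{eq:split}
Q_{i-1}KP_{i-1}=Q_{i-1}\zeta_ie_i^{\top}-h_i\xi_i^{\top}P_i+Q_iKP_i.
\end{equation}
Assume (a) and (b) up to index $i-1$.
Given $\Fc_{i-1}$, the vectors $e_i$ and $h_i$ are fixed.
The three terms in \eqref{eq:split} are then projections of an isotropic Gaussian matrix onto mutually orthogonal subspaces, so they are independent.
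This gives the conditional laws in (a) and (b) for index $i$.
Summing \eqref{eq:split} gives
\[
K=\sum_{i\le k}\big(Q_{i-1}\zeta_ie_i^{\top}-h_i\xi_i^{\top}P_i\big)+Q_kKP_k.
\]
The last term does not contribute to the first $k$ answers, so these are $\Fc_k$-measurable.
Finally, $\Ex\norms{(I-Q_{i-1})\zeta_i}^2\le i/d$ and $\Ex\norms{(I-P_i)\xi_i}^2\le i/d$, which proves (c).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:lln}]
The columns of $\Xi_k$ are independent copies of $\xi$.
Fix $c$ and $c'$.
By \eqref{eq:pgf},
\[
\Ex\iprods{\bar{X}(c),\bar{X}(c')}=\phi(\iprods{c,c'})\,\Ex\norms{X(\xi)}^2.
\]
With $u:=[\Xi_k,\xi]\tilde{c}$, we have $\Ex[\xi_i\mid u]=c_iu$, and hence $\Ex\,\Xi_k^{\top}\bar{X}(c)=c\,\Ex\iprods{\xi,X(\xi)}$.
As functions of $\Xi_k$, both quantities have gradients of norm $\mathcal{O}(\norms{\bar{X}(c)}+\norms{\bar{X}(c')}+\norms{\Xi_k})$, which is bounded in $L^2$.
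The Poincar\'e inequality and \eqref{eq:se} now prove both claims for fixed $c$ and $c'$.

For uniformity, note that $\norms{\bar{X}(c)-\bar{X}(c')}\le\alpha^{-1}(\norms{\Xi_k}+1)\norms{\tilde{c}-\tilde{c}'}$.
Moreover, $c\mapsto\tilde{c}$ is uniformly continuous, $\norms{\Xi_k}$ is bounded in probability, and $\phi$ is uniformly Lipschitz.
It suffices to apply the pointwise result on a finite net of the unit ball, and to let the mesh tend to zero after $d\to\infty$.
\end{proof}

The same lemma applies to the $k+1$ columns $[\Xi_k,\xi]$ and the unit vector $\tilde{b}^k$.
This gives
\begin{equation}\label{eq:hatfacts}
\norms{\hat{x}^k}\approx1,\quad[\Xi_k,\xi]^{\top}\hat{x}^k\approx\beta\tilde{b}^k,\qquad\norms{\hat{y}^k}\approx1,\quad[Z_k,\zeta]^{\top}\hat{y}^k\approx\alpha\tilde{a}^k.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{le:shadow}]
For $w\in\R^p$, consider
\[
\exp\Big(\mathrm{i}\iprods{w,\Xi_jb^j}-\tfrac{1}{2d}(1-\norms{b^j}^2)\norms{w}^2\Big),\qquad j=0,\dots,k.
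\]
This is a martingale with respect to $(\Fc_j)$, because $b_j$ is $\Fc_{j-1}$-measurable.
Its last term is $\Ex[e^{\mathrm{i}\iprods{w,u^k}}\mid\Fc_k]$.
Hence, for every $j\le k$, the conditional law of $u^k$ given $\Fc_j$ is
\[
\Nc\big(\Xi_jb^j,\ (1-\norms{b^j}^2)I/d\big).
\]
The case $j=0$ is (a).
It also follows that $\Ex[\hat{x}^k\mid\Fc_j]=\bar{x}^j$.
By the conditional Poincar\'e inequality,
\begin{equation}\label{eq:mart}
\iprods{e,\hat{x}^k}\approx\iprods{e,\bar{x}^j}\qquad\text{for every $\Fc_j$-measurable unit vector $e$.}
\end{equation}
Put $a_i^{\circ}:=\iprods{e_i,\bar{x}^{i-1}}$.
By \eqref{eq:mart}, $E_k^{\top}\hat{x}^k\approx(a_1^{\circ},\dots,a_k^{\circ})$, so $\sum_{i\le k}(a_i^{\circ})^2\lesssim1$.
Induction on $i$ then gives $(a_i^{\circ})^2\lesssim1-\norms{a^{i-1}}^2$ and $a_i\approx a_i^{\circ}$, which proves (b).
If $E_k$ is $\Fc_j$-measurable, then (b) and \eqref{eq:mart} give $a^k\approx E_k^{\top}\bar{x}^j$, which proves (c).
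\end{proof}

We also need Gordon's inequality \cite{Gor}; see also \cite{TOH}.

\begin{lemma}[\cite{Gor}]\label{le:gordon}
Let $\theta\sim\Nc(0,1/d)$ be independent of $K$.
For finite families $x_i\in\R^p$, $y_j\in\R^n$, $w_{ij}\in\R$, and for every $t\in\R$,
\begin{multline*}
\Pb\Big(\min_i\max_j\big\{w_{ij}+\iprods{Kx_i,y_j}+\theta\norms{x_i}\norms{y_j}\big\}\ge t\Big)\\
\ge\Pb\Big(\min_i\max_j\big\{w_{ij}+\norms{x_i}\iprods{\zeta,y_j}-\norms{y_j}\iprods{\xi,x_i}\big\}\ge t\Big).
\end{multline*}
\end{lemma}

\section{Appendix 2: Proof of Proposition~\ref{pr:post}}\label{apdx:A2}

\subsection{An auxiliary problem}
Fix $k\le NB$ and drop it from the notation.
Define
\[
\gamma(x):=(E^{\top}x,\norms{Px}),\qquad\gamma'(y):=(H^{\top}y,\norms{Qy}),
\]
so that $\norms{\gamma(x)}=\norms{x}$ and $\norms{\gamma'(y)}=\norms{y}$.
Let
\begin{align*}
\Ac(x,y)&:=f(x)-g^{*}(y)+\iprods{[Z,\zeta]\gamma(x),y}-\iprods{[\Xi,\xi]\gamma'(y),x},\\
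\Vc&:=\Ex g_\beta(\zeta)-\Ex f^{*}_\alpha(\xi)+\tfrac12(\beta-\alpha),\\
F_2(x)&:=\sup\{\Lc(x,y):\norms{y}\le2\}.
\end{align*}
Points $x$ and $y$ are always taken in the domains of $f$ and $g^{*}$.
By \eqref{eq:se}, these domains meet the balls of radius $2$ for large $d$.

\begin{lemma}\label{le:transfer}
Let $S$ be an $\Fc_k$-measurable subset of the ball of radius $2$, and let $\eta\in\R$.
If $\Vc+\eta\lesssim\inf_{x\in S}\sup_{\norms{y}\le2}\Ac(x,y)$, then $\Vc+\eta\lesssim\inf_{x\in S}F_2(x)$.
The mirror statement also holds.
\end{lemma}

\begin{proof}
Let $w(x,y):=f(x)-g^{*}(y)+\iprods{(ZE^{\top}-H\Xi^{\top})x,y}$, which is $\Fc_k$-measurable.
Uniformly on the two balls, Lemma~\ref{le:dec}(c) and $\theta\approx0$ give
\[
\Lc(x,y)\approx w(x,y)+\iprods{KPx,Qy}+\theta\norms{Px}\norms{Qy}.
\]
Since $E^{\top}\xi\approx0$ and $H^{\top}\zeta\approx0$, we also have, uniformly,
\[
\Ac(x,y)\approx w(x,y)+\norms{Px}\iprods{\zeta,Qy}-\norms{Qy}\iprods{\xi,Px}.
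\]
Condition on $\Fc_k$.
By Lemma~\ref{le:dec}(b), Lemma~\ref{le:gordon} compares the two right-hand sides on finite index sets.

To pass to the full sets, partition them into finitely many cells of diameter at most $\epsilon$.
In each cell, keep one point at which $f$, respectively $g^{*}$, is within $\epsilon$ of its infimum over the cell.
All other terms are Lipschitz continuous on the balls, so both min-max values converge as $\epsilon\to0$.
Thus the conditional probability that the first min-max value is at least $t$ is no smaller than the conditional probability that the second exceeds $t$.
Taking expectations with $t<\Vc+\eta$ at a fixed distance from $\Vc+\eta$ proves the claim.
\end{proof}

\begin{lemma}\label{le:growth}
Uniformly over $\norms{x}\le2$ and $\norms{y}\le2$,
\begin{align}
\Vc+\tfrac{\alpha}{2}\big(\norms{x-\hat{x}}^2-\norms{\gamma(x)-\tilde{a}}^2\big)&\lesssim\Ac(x,\hat{y}),\label{eq:P}\\
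\Ac(\hat{x},y)&\lesssim\Vc-\tfrac{\beta}{2}\big(\norms{y-\hat{y}}^2-\norms{\gamma'(y)-\tilde{b}}^2\big).\label{eq:D}
\end{align}
\end{lemma}

\begin{proof}
Let $u$ and $v$ be as in \eqref{eq:hat}.
Lemma~\ref{le:shadow}(b) and \eqref{eq:hatfacts} give $\gamma'(\hat{y})\approx\tilde{b}$ and $[Z,\zeta]^{\top}\hat{y}\approx\alpha\tilde{a}$.
Hence, uniformly in $x$,
\begin{equation}\label{eq:Ay}
\Ac(x,\hat{y})\approx f(x)-\iprods{u,x}+\alpha\iprods{\gamma(x),\tilde{a}}-g^{*}(\hat{y}).
\end{equation}
By Lemma~\ref{le:shadow}(a), $u$ and $v$ have the laws of $\xi$ and $\zeta$.
The gradients $X$ and $Y$ of $f^{*}_\alpha$ and $g_\beta$ are bounded in $L^2$, so the Poincar\'e inequality gives $f^{*}_\alpha(u)\approx\Ex f^{*}_\alpha(\xi)$ and $g_\beta(v)\approx\Ex g_\beta(\zeta)$.
Using \eqref{eq:hatfacts} again,
\begin{equation}\label{eq:gy}
-g^{*}(\hat{y})=g_\beta(v)-\iprods{v,\hat{y}}+\tfrac{\beta}{2}\norms{\hat{y}}^2\approx\Ex g_\beta(\zeta)-\alpha+\tfrac{\beta}{2}.
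\end{equation}
By strong convexity of the problem defining $\hat{x}$, every $x$ satisfies
\begin{equation}\label{eq:fx}
f(x)-\iprods{u,x}\ge-f^{*}_\alpha(u)-\tfrac{\alpha}{2}\norms{x}^2+\tfrac{\alpha}{2}\norms{x-\hat{x}}^2.
\end{equation}
Finally, $\iprods{\gamma(x),\tilde{a}}-\frac12\norms{x}^2=\frac12-\frac12\norms{\gamma(x)-\tilde{a}}^2$.
Substituting these three relations into \eqref{eq:Ay} gives \eqref{eq:P}, and \eqref{eq:D} is its mirror statement.
\end{proof}

\subsection{The optimal value and the norms of the solution}
\begin{lemma}\label{le:norms}
With high probability, \eqref{eq:sp} has a saddle-point.
Moreover, $\norms{x^{\star}}\approx1$, $\norms{y^{\star}}\approx1$, and $F_2(x^{\star})\approx\Vc$.
\end{lemma}

\begin{proof}
Take $k=0$.
Then $\hat{x}=X(\xi)$, $\hat{y}=Y(\zeta)$, and
\[
\Ac(x,y)=f(x)-g^{*}(y)+\norms{x}\iprods{\zeta,y}-\norms{y}\iprods{\xi,x}.
\]

\textit{Step 1: the restricted value.}
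The restriction of $\Lc$ to the two balls of radius $2$ has a saddle-point, with value $\min_{\norms{x}\le2}F_2(x)$.
Since $\norms{x-\hat{x}}\ge|\norms{x}-\norms{\hat{x}}|$, the estimates \eqref{eq:P} and \eqref{eq:D} give
\begin{equation}\label{eq:flat}
\Vc\lesssim\Ac(x,\hat{y})\qquad\text{and}\qquad\Ac(\hat{x},y)\lesssim\Vc
\end{equation}
uniformly on the balls.
By Lemma~\ref{le:transfer} and its mirror statement, the restricted value is $\approx\Vc$.

\textit{Step 2: growth on two spheres.}
Fix a small $\delta>0$ and $c\in\{1-\delta,1+\delta\}$.
Put $\hat{x}_c:=X_{\alpha/c}(\xi)$ and $\hat{y}_c:=Y_{c\beta}(c\zeta)$.
By \eqref{eq:nondeg} and concentration, there is $\eta_0>0$ such that, w.h.p.,
\begin{equation}\label{eq:sep}
\max\{\norms{\hat{x}_c-c\hat{x}}^2,\ \norms{\hat{y}_c-\hat{y}}^2\}\ge\eta_0.
\end{equation}
Monotonicity of $\partial g^{*}$ gives $\norms{\hat{y}_c-\hat{y}}\le\frac{\delta}{c\beta}\norms{\zeta-\beta\hat{y}}$.
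So, for small $\delta$, we have w.h.p.
\[
\norms{\hat{y}_c-\hat{y}}\le\tfrac12,\qquad\norms{\hat{y}_c}\le2,\qquad\iprods{\zeta,\hat{y}_c}>0.
\]

Let $\Phi(x):=f(x)-\iprods{\xi,x}+\frac{\alpha}{2c}\norms{x}^2+\frac{\alpha c}{2}-g^{*}(\hat{y})$.
Its minimizer is $\hat{x}_c$.
By \eqref{eq:fx} and \eqref{eq:gy},
\[
\Vc+\tfrac{\alpha}{2c}\norms{x-c\hat{x}}^2\lesssim\Phi(x)\qquad\text{uniformly over all $x$.}
\]
On the sphere $\norms{x}=c$, \eqref{eq:Ay} reads $\Ac(x,\hat{y})\approx\Phi(x)$, and $\Phi(x)\ge\Phi(\hat{x}_c)$.
Hence, uniformly on this sphere,
\begin{equation}\label{eq:g1}
\Vc+\tfrac{\alpha}{2c}\max\{\norms{x-c\hat{x}}^2,\ \norms{\hat{x}_c-c\hat{x}}^2\}\lesssim\Ac(x,\hat{y}).
\end{equation}

Next, $\hat{y}_c$ maximizes the $c\beta$-strongly concave function $c\iprods{\zeta,y}-g^{*}(y)-\frac{c\beta}{2}\norms{y}^2$.
Using also $\frac12(\norms{\hat{y}_c}^2-\norms{\hat{y}}^2)\ge\norms{\hat{y}}(\norms{\hat{y}_c}-\norms{\hat{y}})$, we get for $\norms{x}=c$ that
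\[
\Ac(x,\hat{y}_c)-\Ac(x,\hat{y})\ge\tfrac{c\beta}{2}\norms{\hat{y}_c-\hat{y}}^2+(\norms{\hat{y}_c}-\norms{\hat{y}})\big(c\beta\norms{\hat{y}}-\iprods{\xi,x}\big).
\]
Since $c\beta\norms{\hat{y}}\approx\iprods{\xi,c\hat{x}}$ and $\norms{\xi}\le2$ w.h.p., this and \eqref{eq:flat} give
\begin{equation}\label{eq:g2}
\Vc+\tfrac{c\beta}{2}\norms{\hat{y}_c-\hat{y}}^2-\norms{x-c\hat{x}}\lesssim\Ac(x,\hat{y}_c).
\end{equation}
If $\norms{\hat{x}_c-c\hat{x}}^2\ge\eta_0$ or $\norms{x-c\hat{x}}\ge c\beta\eta_0/4$, we use \eqref{eq:g1}.
Otherwise, we use \eqref{eq:sep} and \eqref{eq:g2}.
It follows that there is $\eta>0$ such that, w.h.p., the function
\[
\Ac^{+}(x):=\max\{\Ac(x,\hat{y}),\ \Ac(x,\hat{y}_{1-\delta}),\ \Ac(x,\hat{y}_{1+\delta})\}
\]
is at least $\Vc+\eta$ on both spheres $\norms{x}=1\pm\delta$.

\textit{Step 3: conclusion.}
The function $\Ac^{+}$ is convex w.h.p., because $\iprods{\zeta,y}>0$ for the three points $y$.
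Also, $\Ac^{+}(\hat{x})\lesssim\Vc$ by \eqref{eq:flat}, and $\norms{\hat{x}}\approx1$.
If $|\norms{x}-1|\ge\delta$, then the segment from $\hat{x}$ to $x$ meets one of the two spheres.
By convexity, $\Ac^{+}(x)\ge\Vc+\eta$ for all such $x$, w.h.p.
Lemma~\ref{le:transfer} and Step 1 now show that, w.h.p., every restricted saddle-point has $|\norms{x}-1|<\delta$.
By symmetry, it also has $|\norms{y}-1|<\delta$.

Such a point is interior to the balls, so it is a saddle-point of \eqref{eq:sp}.
The set of all saddle-points is convex, and those inside the balls are restricted saddle-points.
Hence, this set cannot reach the boundary of the balls, and it coincides with the restricted one.
As $\delta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The induction}
\begin{proof}[Proof of Proposition~\ref{pr:post}]
Existence and the statements on the norms are in Lemma~\ref{le:norms}.
We prove \eqref{eq:post} by induction on $k$.
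The relation $E_k^{\top}x^{\star}\approx a^k$ is empty for $k=0$.
Assume that it holds for some $k$.
Together with $\norms{x^{\star}}\approx1$, it gives $\gamma(x^{\star})\approx\tilde{a}^k$.

Let $\omega$ be $\Fc_k$-measurable and $1$-Lipschitz, and put $\bar{\omega}:=\Ex[\omega(\hat{x}^k)\mid\Fc_k]$.
The conditional Poincar\'e inequality gives $\omega(\hat{x}^k)\approx\bar{\omega}$.
For $\delta>0$, consider the $\Fc_k$-measurable set
\[
S:=\big\{x:\ \norms{x}\le2,\ \ \norms{\gamma(x)-\tilde{a}^k}\le\delta/4,\ \ |\omega(x)-\bar{\omega}|\ge\delta\big\}.
\]
With high probability, every $x\in S$ satisfies $\norms{x-\hat{x}^k}\ge\delta/2$, and $\norms{\hat{y}^k}\le2$.
By \eqref{eq:P} and Lemma~\ref{le:transfer},
\[
\Vc+\tfrac{3}{32}\alpha\delta^2\lesssim\inf_{x\in S}F_2(x).
\]
Since $F_2(x^{\star})\approx\Vc$, we have $x^{\star}\notin S$ w.h.p.
But $x^{\star}$ satisfies the first two conditions defining $S$ w.h.p., so $|\omega(x^{\star})-\bar{\omega}|<\delta$ w.h.p.
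This proves the second relation in \eqref{eq:post}, and \eqref{eq:postlin} follows by taking $\omega$ linear.

If $k<NB$, we apply \eqref{eq:postlin} to $e_{k+1}$ and use Lemma~\ref{le:shadow}(b) to get $\iprods{e_{k+1},x^{\star}}\approx a_{k+1}$.
Hence, $E_{k+1}^{\top}x^{\star}\approx a^{k+1}$, which completes the induction.
The statements for $y^{\star}$ follow by symmetry.
\end{proof}

\end{document}
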